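\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\ab}{\alpha_{\rm ball}}
\newcommand{\eps}{\varepsilon}

\title{The optimal exponential gap between Dirichlet and Neumann eigenvalues on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Psi(d,k,\Omega)$ be the largest shift for which the Neumann and Dirichlet eigenvalues of $\Omega\subset\R^d$ satisfy $\mu_{k+\Psi}\le\lambda_k$. Filonov proved that $\Psi\ge C(e/2)^d$ if $k=1$ or if $\Omega$ is convex. He conjectured that $\Psi\ge Ce^{\alpha d}$ for some $\alpha>0$, all $k$ and all $\Omega$. We prove this for every $\alpha<\ab=\sqrt2\log(1+\sqrt2)-\log2$. The threshold is optimal. More generally, we determine $\inf_\Omega\log\Psi(d,k,\Omega)$ up to a factor $1+o(1)$ as $d\to\infty$, uniformly in $k$, and show that the ball is asymptotically extremal. We also prove $\mu_{k+d}<\lambda_k$ for all $k$, without convexity, in every dimension $d\ge90$.
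\end{abstract}

\section{Introduction}

Throughout, a \emph{domain} is a bounded connected open set $\Omega\subset\R^d$, $d\ge2$, for which the embedding $H^1(\Omega)\subset L^2(\Omega)$ is compact. Let $\lambda_1\le\lambda_2\le\dots$ and $0=\mu_1\le\mu_2\le\dots$ be its Dirichlet and Neumann eigenvalues. Following \cite{F26}, put
\[
\Psi(d,k,\Omega)=\#\{j:\mu_j\le\lambda_k\}-k .
\]

\subsection*{Known results}

Friedlander \cite{Fr} and Filonov \cite{F04} proved that $\Psi\ge1$. Levine and Weinberger \cite{LW} proved that $\Psi\ge d$ on convex domains. The same bound is conjectured for all domains \cite[Conjecture 3.2.42]{LMP}. Rohleder \cite{R25,R26} proved it for simply connected planar Lipschitz domains. Tang and Zhang \cite{TZ} proved $\mu_3<\lambda_1$ for planar Lipschitz domains, and Filonov \cite{F26b} proved it for $d\ge3$.

Using a theorem of Safarov and Filonov \cite{SF}, Freitas and Gama \cite{FG} showed that $\Psi\ge\lfloor C_\Omega k^{1-3/d}\rfloor$ on Lipschitz domains when $d\ge4$. Their constant depends on the domain. To our knowledge, $\Psi\ge1$ has remained the best bound that holds uniformly over all domains and all $k$; see the introduction of \cite{R26}.

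The best results in large dimensions are due to Filonov \cite{F26}:
\begin{equation}\label{eq:old}
\Psi(d,k,\Omega)\ge C(e/2)^d\qquad\text{if $k=1$, or if $\Omega$ is convex.}
\end{equation}
He conjectured \cite[Conjecture 1.5]{F26} that there are absolute constants $C_*,\alpha_*>0$ such that $\Psi\ge C_*e^{\alpha_*d}$ for all $k$ and $\Omega$. His computation for the ball with $k=1$ shows that necessarily
\[
\alpha_*\le\ab:=\sqrt2\log(1+\sqrt2)-\log2=0.5533\ldots
\]
For comparison, $e/2=1.359\ldots$ and $e^{\ab}=1.738\ldots$

\subsection*{New results}

Define increasing bijections $g,h$ of $[0,\infty)$, and a function $A$ on $[0,\infty)$, by
\[
g(m)=(m+1)\log(m+1)-m\log m,\qquad h\bigl(m(m+1)\bigr)=g(m),\qquad
A(\beta)=h\bigl(h^{-1}(\beta)+\tfrac14\bigr).
\]
Then $A$ is increasing, $A(\beta)>\beta$, and $A(0)=g\bigl(\frac{\sqrt2-1}2\bigr)=\ab$.

\begin{theorem}\label{thm:main}
Let $d\ge40$, $k\ge1$ and $\beta=d^{-1}\log k$. Every domain $\Omega\subset\R^d$ satisfies
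\begin{equation}\label{eq:lower}
\Psi(d,k,\Omega)\ge d^{-9}\exp\Bigl((d-4)A(\beta)-\sqrt{2d\log(d+1)}\Bigr).
\end{equation}
A ball $B\subset\R^d$ satisfies, with an absolute constant $C$,
\begin{equation}\label{eq:upper}
\Psi(d,k,B)\le\exp\bigl((d+C)A(\beta)+Cd^{1/3}\bigr).
\end{equation}
In particular, uniformly in $k$, both $\inf_\Omega\log\Psi(d,k,\Omega)$ and $\log\Psi(d,k,B)$ are equal to
\[
\Bigl(1+O\bigl(\sqrt{d^{-1}\log d}\,\bigr)\Bigr)\,dA(\beta).
\]
\end{theorem}

Since $A\ge A(0)=\ab$, and $\Psi\ge1$ in every dimension, we obtain the following.

\begin{corollary}\label{cor:conj}
For every $\alpha<\ab$ there is $C_\alpha>0$ such that $\Psi(d,k,\Omega)\ge C_\alpha e^{\alpha d}$ for all $d\ge2$, all $k\ge1$ and all domains $\Omega\subset\R^d$. Moreover,
\[
\lim_{d\to\infty}\frac1d\log\inf_{k,\Omega}\Psi(d,k,\Omega)=\ab .
\]
\end{corollary}

Thus Filonov's conjecture is true. The convexity assumption in \eqref{eq:old} is unnecessary, and $e/2$ can be replaced by any base below the optimal threshold $e^{\ab}$. The improvement of the base is new even for convex domains and $k=1$. We do not decide the endpoint $\alpha=\ab$.

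\begin{corollary}\label{cor:LW}
If $d\ge90$, then $\mu_{k+d}<\lambda_k$ for all $k\ge1$ and all domains $\Omega\subset\R^d$.
\end{corollary}

The numbers $40$ and $90$ have not been optimized. The proofs rest on two estimates for the counting functions
\[
N(\lambda)=\#\{j:\mu_j<\lambda\},\qquad D(\lambda)=\#\{j:\lambda_j\le\lambda\}.
\]
Note that $\Psi\ge N(\lambda_k)-D(\lambda_k)$. Let $\omega_d$ be the volume of the unit ball. We write
\[
V=|\Omega|=\omega_dR^d,\qquad \nu=\frac{R\sqrt\lambda}{d},\qquad
W=\frac{\omega_dV\lambda^{d/2}}{(2\pi)^d}.
\]
The numbers $N,D,\nu,W$ are unchanged when $\Omega$ is dilated and $\lambda$ is rescaled accordingly.

\begin{theorem}\label{thm:neu}
For every $d\ge2$, every domain and every $\lambda>0$,
\[
N(\lambda)\ge\frac1{5d^{3/2}}\exp\Bigl(d\,h(\nu^2)-\sqrt{2d\log(d+1)}\Bigr).
\]
\end{theorem}

\begin{theorem}\label{thm:gap}
Let $d\ge40$ and $\gamma=1-\frac3{d-2}$. For every domain and every $\lambda>0$,
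\[
N(\lambda)-D(\lambda)\ge\frac{W^\gamma}{1000\,d^4}
\qquad\text{and}\qquad
N(\lambda)-D(\lambda)\ge\frac{N(\lambda)^\gamma}{4000\,d^{9/2}} .
\]
\end{theorem}

In particular, $\Psi\ge k^\gamma/(4000\,d^{9/2})$ for $d\ge40$. The exponent is slightly smaller than the exponent $1-3/d$ of \cite{FG}, but the constant does not depend on the domain. The exponent conjectured in \cite{FG} is $1-1/d$.

\subsection*{Methods}

Theorem \ref{thm:neu} combines Kr\"oger's averaging over plane waves \cite{Kr} with a sharp Schatten norm inequality whose maximizers are Gaussian. We prove that inequality from a tensorization lemma of King \cite{King}, rotation invariance as in Lieb \cite{Lieb}, and a heat flow interpolation in the spirit of Neveu \cite{Nev}. Related theorems on Gaussian maximizers appear in quantum information theory; see \cite{DTGA,GA}. We do not use them.

Theorem \ref{thm:gap} uses solutions of the Helmholtz equation as test functions, as in \cite{F04,SF}. What replaces convexity is a dichotomy. If $D$ is much smaller than $W$, Kr\"oger's inequality suffices. Otherwise, the Fourier transform of $1_\Omega$ must have substantial mass at low frequencies. A kernel splitting of Stein--Tomas type \cite{Tom} then yields many test functions, with constants polynomial in $d$.

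\section{Preliminaries and the Dirichlet spectrum}

We use the following published results. Here $B_R$ is the ball with the same volume as $\Omega$, and $j_s$ is the first positive zero of the Bessel function $J_s$.
\begin{itemize}
\item Kr\"oger's inequality \cite{Kr}: $N(\lambda)\ge2W/(d+2)$.
\item Luttinger's inequality \cite{Lut,BLL}: $\sum_je^{-t\lambda_j(\Omega)}\le\sum_je^{-t\lambda_j(B_R)}$ for $t>0$. It contains the Faber--Krahn inequality $R\sqrt{\lambda_1}\ge j_{d/2-1}$.
\item The Lieb--Thirring trace inequality \cite{LT}: $\tr(X^{1/2}YX^{1/2})^p\le\tr(X^pY^p)$ for positive semidefinite matrices $X,Y$ and $p\ge1$.
\item The bounds $s+1.85\,s^{1/3}\le j_s\le s+Cs^{1/3}$ for $s\ge1$ \cite{QW}.
\end{itemize}
Stirling's formula gives
\begin{equation}\label{eq:stir}
\frac1{2\sqrt d}\le\omega_d\Bigl(\frac d{2\pi e}\Bigr)^{d/2}\le1\qquad(d\ge2).
\end{equation}

If $v=m(m+1)$, then $h'(v)=\log(1+1/m)/(2m+1)$. This is decreasing, so $h$ is concave and $A$ is $1$-Lipschitz. Also $\log(1+1/m)\le\frac12\bigl(\frac1m+\frac1{m+1}\bigr)$, so $vh'(v)\le\frac12$. Hence
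\begin{equation}\label{eq:h}
h(cv)\le h(v)+\tfrac12\log c\qquad(c\ge1).
\end{equation}
Directly from the definitions,
\begin{equation}\label{eq:A}
A(g(a))=h\bigl((a+\tfrac12)^2\bigr)\qquad(a\ge0).
\end{equation}

\begin{lemma}\label{lem:dir}
If $\lambda=\lambda_k$, then $\nu\ge\frac12$ and $h(\nu^2)\ge A(d^{-1}\log k)$.
\end{lemma}

\begin{proof}
Scale so that $R=1$, and put $b=\sqrt{\lambda_k}=d\nu$. By the min--max principle, $\lambda_j(B_1)+b^2$ is at least the $j$-th eigenvalue of $-\Delta+b^2|x|^2$ on $\R^d$. The eigenvalues of this operator are $b(d+2n_1+\dots+2n_d)$ with integers $n_i\ge0$. Luttinger's inequality therefore gives
\[
ke^{-tb^2}\le e^{tb^2}e^{-tbd}(1-e^{-2tb})^{-d}\qquad(t>0).
\]
With $z=e^{-2tb}$ and $a=\nu-\frac12$, this says that $k^{1/d}\le z^{-a}/(1-z)$ for all $z\in(0,1)$. Letting $z\to0$ shows that $a\ge0$. Letting $z\to a/(a+1)$ gives $d^{-1}\log k\le g(a)$. Now apply \eqref{eq:A}.
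\end{proof}

\section{The Neumann spectrum}

The main step is the following estimate.

\begin{proposition}\label{prop:renyi}
Let $\varrho$ be the operator on $L^2(\Omega)$ with kernel $V^{-1}e^{-|x-y|^2/2}$. Define $v>0$ by $V=(2\pi ev)^{d/2}$. Then, for every $\eps>0$,
\[
\tr\varrho^{1+\eps}\le\exp\bigl(-\eps d\,h(v)+\eps^2d/2\bigr).
\]
\end{proposition}

\subsection{A seminorm and its tensorization}

Fix $p>1$. Let $\mathcal H_n$ be the $L^2$ space of the standard Gaussian measure on $\R^n$. For $x\in\R^n$, let $P_x$ be the orthogonal projection onto the unit vector $e_x(\xi)=e^{ix\cdot\xi}$ of $\mathcal H_n$. For $f\in L^1(\R^n)$, set
\[
\rho(f)=\int f(x)P_x\,dx,\qquad \cS(f)=\bigl(\tr|\rho(f)|^p\bigr)^{1/p}.
\]
We have $\langle e_x,e_y\rangle=e^{-|x-y|^2/2}$. So, for $f\ge0$, the operator $\rho(f)$ has the same nonzero eigenvalues as the integral operator with kernel
\begin{equation}\label{eq:gram}
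\sqrt{f(x)}\,e^{-|x-y|^2/2}\sqrt{f(y)} .
\end{equation}
The following properties are immediate.
\begin{itemize}
\item[(a)] $\cS$ is a seminorm and $\cS(f)\le\|f\|_1$. If $0\le f_1\le f_2$, then $\cS(f_1)\le\cS(f_2)$.
\item[(b)] $\cS$ is invariant under translations and orthogonal maps of $\R^n$, since these conjugate $\rho(f)$ by unitary operators.
\item[(c)] $\cS(f_1\otimes f_2)=\cS(f_1)\cS(f_2)$, since $P_{(x,y)}=P_x\otimes P_y$.
\end{itemize}
The next lemma is King's argument \cite{King} in our setting.

\begin{lemma}\label{lem:king}
Let $0\le F\in L^1(\R^n\times\R)$ and $f(x)=\cS(F(x,\cdot))$. Then $\cS(F)\le\cS(f)$.
\end{lemma}

\begin{proof}
Take points $x_1,\dots,x_I$, weights $w_i>0$, and positive semidefinite matrices $M_i$ of a common size with $\tr M_i^p=1$. We claim that
\begin{equation}\label{eq:king}
\tr\Bigl(\sum_iw_iP_{x_i}\otimes M_i\Bigr)^p\le\tr\Bigl(\sum_iw_iP_{x_i}\Bigr)^p.
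\end{equation}
Let $Z:\mathbb C^I\to\mathcal H_n$ send the $i$-th basis vector to $\sqrt{w_i}\,e_{x_i}$. Put $X=Z^*Z$ and $M=\bigoplus_iM_i$. The operator on the left of \eqref{eq:king} is $(Z\otimes1)M(Z\otimes1)^*$. It has the same nonzero eigenvalues as $(X\otimes1)^{1/2}M(X\otimes1)^{1/2}$. By the Lieb--Thirring inequality, the left side of \eqref{eq:king} is at most
\[
\tr\bigl((X^p\otimes1)M^p\bigr)=\sum_i(X^p)_{ii}\tr M_i^p=\tr X^p=\tr(ZZ^*)^p .
\]
This proves \eqref{eq:king}.

If $F$ is continuous with compact support, apply \eqref{eq:king} to the Riemann sums for $\rho(F)$ on product grids, with $w_iM_i$ the sum over the last variable. The sums converge in trace norm, and the lemma follows for such $F$. By (a), both sides of the asserted inequality are continuous in $F\in L^1$. This gives the general case.
\end{proof}

\subsection{Gaussians are optimal}

Let $G_v$ be the centered Gaussian probability density on $\R$ with variance $v$. Write
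\[
v=(2\sinh t)^{-2}=\frac z{(1-z)^2},\qquad z=e^{-2t},\quad t>0 .
\]
For $f=G_v$, the kernel \eqref{eq:gram} is a multiple of $\exp\bigl(-\frac{1+z^2}{4z}(x^2+y^2)+xy\bigr)$. By Mehler's formula its eigenvalues are proportional to $z^j$, $j\ge0$. Its trace is $1$, so they equal $(1-z)z^j$. Thus
\begin{equation}\label{eq:gauss}
\cS(G_v)=\frac{1-z}{(1-z^p)^{1/p}}=\frac{2\sinh t}{(2\sinh pt)^{1/p}},
\qquad
\|G_v\|_q=q^{-\frac1{2q}}(2\pi v)^{-\frac{q-1}{2q}} .
\end{equation}

\begin{lemma}\label{lem:opt}
Fix $v=(2\sinh t)^{-2}$. Put $G=G_v$, $q=\tanh(pt)/\tanh t>1$, and $c_0=\cS(G)/\|G\|_q$. Then
\[
\cS(f)\le c_0^{\,d}\,\|f\|_q\qquad\text{for all $d\ge1$ and all }0\le f\in L^1(\R^d)\cap L^q(\R^d).
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:king}, Fubini's theorem and induction reduce the statement to $d=1$. Let $Y$ be a centered Gaussian random variable with density $G^q/\|G\|_q^q$, and put
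\[
\cM(u)=\frac{\cS(uG)}{\cS(G)} .
\]
For $f=uG$, the required inequality reads
\begin{equation}\label{eq:hyper}
\cM(u)\le\bigl(\mathbb E\,u(Y)^q\bigr)^{1/q}.
\end{equation}

\emph{Step 1: Gaussian functions.}
By \eqref{eq:gauss}, for the Gaussian of variance $(2\sinh r)^{-2}$ the ratio $\cS(f)/\|f\|_q$ is a constant multiple of $(\sinh r)^{1/q}(\sinh pr)^{-1/p}$. Its logarithmic derivative in $r$ is
\[
\coth(pr)\Bigl(\frac1q\,\frac{\tanh pr}{\tanh r}-1\Bigr).
\]
The function $\tanh(pr)/\tanh r$ is strictly decreasing, since its logarithmic derivative is $2p/\sinh(2pr)-2/\sinh(2r)<0$. So the ratio is largest at $r=t$. By (b) and homogeneity, \eqref{eq:hyper} holds for every
\[
u(y)=\exp(a_0+a_1y+a_2y^2),\qquad a_i\in\R,\quad a_2<1/(2v).
\]

\emph{Step 2: splitting into small steps.}
Let $u=\delta+\psi$, where $\delta>0$ and $0\le\psi\in C_c^\infty(\R)$. Fix a large integer $n$. For bounded continuous $w\ge0$, define
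\[
(Qw)(x)=\cM\bigl(y\mapsto w(x+y/\sqrt n)\bigr).
\]
By (a), the map $Q$ preserves this class of functions, and it is monotone and positively homogeneous. The function
\[
F(x_1,\dots,x_n)=u\Bigl(\frac{x_1+\dots+x_n}{\sqrt n}\Bigr)\prod_{i=1}^nG(x_i)
\]
is a rotation of $(uG)\otimes G\otimes\dots\otimes G$. By (b) and (c), $\cS(F)=\cM(u)\cS(G)^n$. Applying Lemma \ref{lem:king} successively in $x_n,x_{n-1},\dots$ gives $\cS(F)\le\cS(G)^n(Q^nu)(0)$. Hence
\begin{equation}\label{eq:split}
\cM(u)\le(Q^nu)(0).
\end{equation}

\emph{Step 3: each small step is almost Gaussian.}
For $0\le s\le1$, put
\[
u_s(x)=\bigl(\mathbb E\,u(x+\sqrt s\,Y)^q\bigr)^{1/q}\ge\delta,\qquad \varphi_s=\log u_s .
\]
The function $\varphi_s$ and its first three derivatives in $x$ are bounded, uniformly in $s$. In this step, constants may depend on $u,p,v$, but not on $x,y,s,n$. For fixed $x$ and $s\le1-1/n$, let
\[
\widetilde u(y)=\exp\Bigl(\varphi_s(x)+\varphi_s'(x)\frac y{\sqrt n}+\varphi_s''(x)\frac{y^2}{2n}\Bigr).
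\]
For large $n$, Step 1 applies to $\widetilde u$, and Taylor's formula gives
\[
|u_s(x+y/\sqrt n)-\widetilde u(y)|\le Cn^{-3/2}|y|^3e^{y^2/(4v)} .
\]
After multiplication by $G(y)$, the right side has norm $O(n^{-3/2})$ in both $L^1$ and $L^q$. Using (a), then Step 1, then Minkowski's inequality, we get
\begin{align*}
(Qu_s)(x)&\le\cM(\widetilde u)+O(n^{-3/2})
\le\bigl(\mathbb E\,\widetilde u(Y)^q\bigr)^{1/q}+O(n^{-3/2})\\
&\le\bigl(\mathbb E\,u_s(x+Y/\sqrt n)^q\bigr)^{1/q}+O(n^{-3/2})
=u_{s+1/n}(x)+O(n^{-3/2}).
\end{align*}
Since $u_{s+1/n}\ge\delta$, it follows that $Qu_s\le(1+Cn^{-3/2})u_{s+1/n}$. Iterating and using \eqref{eq:split},
\[
\cM(u)\le(1+Cn^{-3/2})^n\,u_1(0).
\]
Letting $n\to\infty$ proves \eqref{eq:hyper} for $u=\delta+\psi$. Letting $\delta\to0$ proves the lemma for $0\le f\in C_c^\infty(\R)$. Approximation in $L^1\cap L^q$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:renyi}]
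Take $p=1+\eps$ and $f=1_\Omega/V$, so that $\tr\varrho^p=\cS(f)^p$. Let $q$ be as in Lemma \ref{lem:opt}. Since $V=(2\pi ev)^{d/2}$, formula \eqref{eq:gauss} gives
\[
\frac{\|f\|_q^{1/d}}{\|G_v\|_q}=\exp\Bigl(\frac{\log q-(q-1)}{2q}\Bigr)\le1 .
\]
Hence $\cS(f)\le\cS(G_v)^d$. In other words,
\[
\tr\varrho^p\le e^{d\chi(p)},\qquad\text{where }\chi(r)=r\log(1-z)-\log(1-z^r).
\]
Put $m=z/(1-z)$, so that $m(m+1)=v$. Then
\[
\chi(1)=0,\qquad \chi'(1)=-g(m)=-h(v),\qquad \chi''(r)=\frac{t^2}{\sinh^2(rt)}\le1\quad(r\ge1).
\]
Taylor's formula finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:neu}}

Scale so that $\lambda=d+1$. Let $\Pi$ be the projection onto the span of the Neumann eigenfunctions with $\mu_j<\lambda$. Its rank is $N=N(\lambda)$. The unit vectors $w_\xi(x)=V^{-1/2}e^{ix\cdot\xi}$ of $L^2(\Omega)$ satisfy
\[
|\xi|^2=\|\nabla w_\xi\|^2\ge(d+1)\bigl(1-\|\Pi w_\xi\|^2\bigr).
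\]
Average over a standard Gaussian vector $\xi\in\R^d$. The mean of $|\xi|^2$ is $d$, and the mean of the projections onto $w_\xi$ is $\varrho$. Thus $\tr(\Pi\varrho)\ge1/(d+1)$.

H\"older's inequality gives $(\tr\Pi\varrho)^{1+\eps}\le N^\eps\tr\varrho^{1+\eps}$. So Proposition \ref{prop:renyi} yields
\[
\log N\ge d\,h(v)-\frac{\eps d}2-\Bigl(1+\frac1\eps\Bigr)\log(d+1).
\]
With $\eps=\sqrt{2\log(d+1)/d}$, this becomes
\[
\log N\ge d\,h(v)-\sqrt{2d\log(d+1)}-\log(d+1).
\]
Finally, by \eqref{eq:stir},
\[
\Bigl(\frac v{\nu^2}\Bigr)^{d/2}=\omega_d\Bigl(\frac d{2\pi e}\Bigr)^{d/2}\Bigl(\frac d{d+1}\Bigr)^{d/2}\in\Bigl[\frac1{2\sqrt{ed}},\,1\Bigr].
\]
Hence \eqref{eq:h} gives $d\,h(v)\ge d\,h(\nu^2)-\log(2\sqrt{ed})$. The theorem follows, because $2(d+1)\sqrt{ed}\le5d^{3/2}$ for $d\ge2$. \qed

\section{The difference of the counting functions}

In this section $d\ge40$. We scale so that $\lambda=1$, and write $N=N(1)$ and $D=D(1)$. Let $\sigma$ be the uniform probability measure on $S^{d-1}$. Define
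\[
\phi(\theta)=\frac1V\int_\Omega e^{-ix\cdot\theta}dx,\qquad
E:L^2(\sigma)\to L^2(\Omega),\quad (Ef)(x)=V^{-1/2}\int e^{ix\cdot\xi}f(\xi)\,d\sigma(\xi).
\]
Let $\xi_a$ also denote multiplication by the $a$-th coordinate. Put
\[
T=E^*E,\qquad K=T-\sum_{a=1}^d\xi_aT\xi_a .
\]
These are self-adjoint trace class operators with kernels $\phi(\xi-\xi')$ and $\frac12|\xi-\xi'|^2\phi(\xi-\xi')$, respectively. They satisfy $T\ge0$ and $K\le T$. Let $r_1\ge r_2\ge\dots$ be the eigenvalues of $T$. Let $n$ be the number of positive eigenvalues of $K$, counted with multiplicity.

\begin{lemma}\label{lem:test}
We have $n\le N-D$ and $\tr(TK)\le r_1^2+\dots+r_n^2$.
\end{lemma}

\begin{proof}
The first claim follows the argument of \cite{F04,SF}. Put $\mathfrak a[u]=\int_\Omega(|\nabla u|^2-|u|^2)$, so that $\mathfrak a[Ef]=-\langle f,Kf\rangle$. Since $-\Delta Ef=Ef$, the range of $E$ is $\mathfrak a$-orthogonal to $H_0^1(\Omega)$.

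Let $X$ be the span of the Dirichlet eigenfunctions with $\lambda_j\le1$. Let $X'$ be the image under $E$ of the span of $n'<\infty$ orthonormal eigenvectors of $K$ with positive eigenvalues. The form $\mathfrak a$ is nonpositive on $X$ and negative definite on $X'$, and the two spaces are $\mathfrak a$-orthogonal. Hence $\dim(X+X')=D+n'$.

Suppose that $N<D+n'$. Then some nonzero $w=u+u'$, with $u\in X$ and $u'\in X'$, is orthogonal to all Neumann eigenfunctions with $\mu_j<1$. Thus
\[
0\le\mathfrak a[w]=\mathfrak a[u]+\mathfrak a[u']\le0 .
\]
It follows that $u'=0$, and that $w\in H_0^1(\Omega)$ is a Neumann eigenfunction with eigenvalue $1$. Its extension by zero is then an $L^2$ solution of $-\Delta w=w$ on $\R^d$. The Fourier transform shows that $w=0$, a contradiction. So $n\le N-D$.

Now let $f_1,\dots,f_n$ be orthonormal eigenvectors of $K$ with positive eigenvalues. Since $T\ge0$ and $K\le T$,
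\[
\tr(TK)\le\sum_{j\le n}\langle f_j,Kf_j\rangle\langle f_j,Tf_j\rangle
\le\sum_{j\le n}\langle f_j,Tf_j\rangle^2
\le\sum_{j\le n}\langle f_j,T^2f_j\rangle\le\sum_{j\le n}r_j^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:fat}
We always have $D\le2\sqrt d\,W$. If $D\ge W/(d+2)$, then
\[
\sqrt{\tr(TK)}\ge\frac1{30d}\,W^{-\frac{d+1}{2d}} .
\]
\end{lemma}

\begin{proof}
By Plancherel's theorem,
\[
d\tau(\theta)=(2\pi)^{-d}V|\phi(\theta)|^2d\theta=\frac W{\omega_d}|\phi(\theta)|^2d\theta
\]
is a probability measure. Since $|\phi|\le1$,
\begin{equation}\label{eq:small}
\tau\{|\theta|<r\}\le Wr^d\qquad(r>0).
\end{equation}

The Dirichlet heat kernel is nonnegative and is bounded by the free heat kernel $p_t(x-y)$. Also $p_t^2=(8\pi t)^{-d/2}p_{t/2}$. Therefore
\[
De^{-2t}\le\sum_je^{-2t\lambda_j}\le\iint_{\Omega\times\Omega}p_t(x-y)^2dx\,dy
=(8\pi t)^{-d/2}V\int e^{-t|\theta|^2/2}d\tau .
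\]
Take $t=d/4$ and use \eqref{eq:stir}. This gives
\begin{equation}\label{eq:fat}
\int e^{-d|\theta|^2/8}d\tau\ge\frac D{2\sqrt d\,W},
\end{equation}
and the first claim follows.

Now assume that $D\ge W/(d+2)$, and put $\ell=\log\bigl(6(d+2)\sqrt d\bigr)$. The right side of \eqref{eq:fat} is at least $3e^{-\ell}$. Let
\[
U=\bigl\{\theta:\ e^{-\ell/d}W^{-1/d}\le|\theta|\le\sqrt{8\ell/d}\,\bigr\}.
\]
By \eqref{eq:small}, the points violating the lower bound on $|\theta|$ contribute at most $e^{-\ell}$ to the integral in \eqref{eq:fat}. The points violating the upper bound also contribute at most $e^{-\ell}$. So
\begin{equation}\label{eq:U}
\int_Ue^{-d|\theta|^2/8}d\tau\ge e^{-\ell}.
\end{equation}
Both $\ell/d$ and $\ell^2/d$ decrease for $d\ge40$, and $\ell<7.4$ when $d=40$. Hence $\ell/d<0.19$ and $2\ell^2/d<2.74$. On $U$ we have $y:=|\theta|^2/4\le2\ell/d<\frac12$, so $\log(1-y)\ge-y-y^2$. Consequently, on $U$,
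\begin{equation}\label{eq:weight}
|\theta|\Bigl(1-\frac{|\theta|^2}4\Bigr)^{\frac{d-3}2}
\ge e^{-\ell/d-2\ell^2/d}\,W^{-1/d}e^{-d|\theta|^2/8}
\ge e^{-3}W^{-1/d}e^{-d|\theta|^2/8}.
\end{equation}

Let $\xi,\xi'$ be independent with law $\sigma$. Then $\xi\cdot\xi'$ has density $b_d(1-s^2)^{(d-3)/2}$ on $[-1,1]$. The bound $1-s^2\le e^{-s^2}$ shows that $b_d\ge\sqrt{(d-3)/(2\pi)}$. The vector $\theta=\xi-\xi'$ has a rotation invariant law, and $|\theta|^2=2-2\xi\cdot\xi'$. Its density is therefore
\[
\frac{b_d}{d\,\omega_d|\theta|}\Bigl(1-\frac{|\theta|^2}4\Bigr)_+^{\frac{d-3}2}.
\]
Using the kernels of $T$ and $K$, and then \eqref{eq:weight} and \eqref{eq:U}, we obtain
\begin{align*}
\tr(TK)&=\frac12\iint|\xi-\xi'|^2|\phi(\xi-\xi')|^2d\sigma(\xi)\,d\sigma(\xi')
=\frac{b_d}{2dW}\int|\theta|\Bigl(1-\frac{|\theta|^2}4\Bigr)_+^{\frac{d-3}2}d\tau\\
&\ge\frac{e^{-3}}{12\sqrt{2\pi}}\sqrt{\frac{d-3}d}\;\frac d{d+2}\cdot d^{-2}W^{-1-1/d}.
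\end{align*}
For $d\ge40$, the factor in front of $d^{-2}W^{-1-1/d}$ exceeds $0.0015>30^{-2}$.
\end{proof}

\begin{lemma}\label{lem:ST}
Put $\kappa=d/2-1$. For every $L>0$,
\[
(r_1^2+\dots+r_n^2)^{1/2}\le\frac{2L\sqrt n}{\pi W}+3\,\Gamma(d/2)(2/L)^\kappa .
\]
\end{lemma}

\begin{proof}
The operator $EE^*$ has the same nonzero eigenvalues as $T$. Its kernel is $V^{-1}u(x-y)$, where
\[
u(x)=\int e^{ix\cdot\xi}d\sigma(\xi)=2^\kappa\Gamma(d/2)F_\kappa(x),\qquad F_s(x)=|x|^{-s}J_s(|x|).
\]
Write $u=\sum_{a=1}^du_a$, where $u_a=-\partial_a^2u=\int\xi_a^2e^{ix\cdot\xi}d\sigma$. Split $EE^*=T_1+T_2$ according to the decomposition
\[
u=\sum_au_a1_{\{|x_a|\le L\}}+\sum_au_a1_{\{|x_a|>L\}} .
\]

Let $x'\in\R^{d-1}$ consist of the coordinates other than $x_a$. Parametrizing the two hemispheres gives
\[
u_a(x)=\frac2{d\,\omega_d}\int_{|\zeta|<1}\sqrt{1-|\zeta|^2}\,\cos\bigl(x_a\sqrt{1-|\zeta|^2}\bigr)e^{ix'\cdot\zeta}\,d\zeta .
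\]
So, for fixed $x_a$, convolution with $u_a$ in the variable $x'$ has norm at most $2(2\pi)^{d-1}/(d\,\omega_d)$ on $L^2(\R^{d-1})$. Integrating over $|x_a|\le L$ and summing over $a$, we bound the operator norm:
\[
\|T_1\|\le\frac{4L(2\pi)^{d-1}}{\omega_dV}=\frac{2L}{\pi W}.
\]

Next, $\partial_aF_s=-x_aF_{s+1}$, so $\partial_a^2F_\kappa=-F_{\kappa+1}+x_a^2F_{\kappa+2}$. We use the recurrence $\frac drJ_{\kappa+1}(r)=J_\kappa(r)+J_{\kappa+2}(r)$ and the bound $|J_s(r)|\le1$ for $s,r\ge0$. With $r=|x|$, they give
\[
\sum_a|\partial_a^2F_\kappa(x)|\le r^{-\kappa}\Bigl(\frac dr|J_{\kappa+1}(r)|+|J_{\kappa+2}(r)|\Bigr)\le3r^{-\kappa}.
\]
If $|x_a|>L$ for some $a$, then $r>L$. So the kernel of $T_2$ is bounded by $3V^{-1}\Gamma(d/2)(2/L)^\kappa$, and its Hilbert--Schmidt norm satisfies $\|T_2\|_{\rm HS}\le3\Gamma(d/2)(2/L)^\kappa$.

Finally, let $P$ project onto the first $n$ eigenvectors of $EE^*$. Then
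\[
(r_1^2+\dots+r_n^2)^{1/2}=\|EE^*P\|_{\rm HS}\le\sqrt n\,\|T_1\|+\|T_2\|_{\rm HS}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Suppose first that $D<W/(d+2)$. Kr\"oger's inequality gives $N-D\ge W/(d+2)$. Since $N-D$ is then a positive integer, $N-D\ge(N-D)^\gamma\ge W^\gamma/(d+2)$. This implies the first inequality of the theorem.

Suppose next that $D\ge W/(d+2)$. Put $\delta=(30d)^{-1}W^{-(d+1)/(2d)}$, and choose $L$ so that $3\Gamma(d/2)(2/L)^\kappa=\delta/2$. Then
\[
L=2\,\Gamma(d/2)^{1/\kappa}(180d)^{1/\kappa}\,W^{\frac{d+1}{d(d-2)}}\le0.8\,d\,W^{\frac{d+1}{d(d-2)}} .
\]
Here we used $(180d)^{1/\kappa}\le7200^{1/19}<1.6$. We also used $\Gamma(d/2)^{1/\kappa}\le\kappa/2\le d/4$, which follows from Stirling's formula because $\kappa\ge19$. Lemmas \ref{lem:test}--\ref{lem:ST} give $\delta\le2L\sqrt n/(\pi W)+\delta/2$. Hence
\[
N-D\ge n\ge\Bigl(\frac{\pi W\delta}{4L}\Bigr)^2\ge\Bigl(\frac\pi{96\,d^2}\Bigr)^2W^{2-\frac{d+1}{d-2}}\ge\frac{W^\gamma}{1000\,d^4}.
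\]
So the first inequality holds in both cases.

The second inequality is trivial if $D\le N/2$. Otherwise $N<2D\le4\sqrt d\,W$ by Lemma \ref{lem:fat}, and the second inequality follows from the first.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:LW}}

\begin{proof}[Proof of \eqref{eq:lower}]
Take $\lambda=\lambda_k$. Theorem \ref{thm:gap}, Theorem \ref{thm:neu} and Lemma \ref{lem:dir} give
\begin{align*}
\log\Psi\ge\log\bigl(N(\lambda)-D(\lambda)\bigr)
&\ge\gamma\log N(\lambda)-\log(4000\,d^{9/2})\\
&\ge\gamma d\,A(\beta)-\sqrt{2d\log(d+1)}-\log(20000\,d^6).
\end{align*}
For $d\ge40$ we have $\gamma d\ge d-4$ and $20000\le d^3$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:upper}]
Let $B$ be the unit ball. Below, $C$ denotes absolute constants. Let $H_M$ be the dimension of the space of spherical harmonics of degree at most $M$. We use the standard bounds
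\[
\binom{M+d-1}{d-1}\le H_M\le\binom{M+d}d,\qquad
\frac{e^{d\,g(M/d)}}{M+d+1}\le\binom{M+d}d\le e^{d\,g(M/d)} .
\]
Since $g(a)\ge\log(1+a)$, they imply
\begin{equation}\label{eq:H}
\frac1{2d}\,e^{(d-2)g(M/d)}\le H_M\le e^{d\,g(M/d)}.
\end{equation}

We first bound $\lambda_k$. Define $a$ by $(d-2)g(a)=d\beta+\log(2d)$, and put $M=\lceil ad\rceil$. Then $H_M\ge k$. By separation of variables and the monotonicity of $j_s$ in $s$,
\[
\nu=\frac{\sqrt{\lambda_k}}d\le\frac{j_{M+d/2-1}}d\le(a+\tfrac12)(1+Cd^{-2/3}).
\]
Now use \eqref{eq:h}, \eqref{eq:A}, the Lipschitz property of $A$, and $\beta\le A(\beta)$. They give
\begin{equation}\label{eq:hball}
h(\nu^2)\le A(g(a))+Cd^{-2/3}\le\Bigl(1+\frac Cd\Bigr)A(\beta)+Cd^{-2/3}.
\end{equation}

We now count the Neumann eigenvalues up to $\lambda_k$. Write $\nu^2=m(m+1)$. By Lemma \ref{lem:dir}, $m\ge(\sqrt2-1)/2$, so $g'(m)<2$. An eigenvalue of angular degree $l$ is at least $l(l+d-2)\ge(l-1)(l-1+d)$. Since $\lambda_k=md(md+d)$, only degrees $l\le md+1$ contribute.

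For each spherical harmonic, the radial Dirichlet form domain has codimension one in the radial Neumann form domain. The radial Dirichlet eigenvalues are the squared positive zeros of $J_{l+d/2-1}$. The $i$-th such zero is at least the $i$-th zero of $J_{1/2}$, which is $i\pi$. So each spherical harmonic contributes at most $1+d\nu/\pi\le2d(m+1)\le2d\,e^{g(m)}$ Neumann eigenvalues. By \eqref{eq:H} and the concavity of $g$,
\[
\#\{j:\mu_j\le\lambda_k\}\le2d\,e^{g(m)}e^{d\,g(m+1/d)}\le2e^2d\,e^{(d+1)h(\nu^2)} .
\]
Together with \eqref{eq:hball}, this proves \eqref{eq:upper}. The last assertion of Theorem \ref{thm:main} follows from \eqref{eq:lower}, \eqref{eq:upper} and $A(\beta)\ge\ab$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:LW}]
Let $d\ge90$ and $\lambda=\lambda_k$. The Faber--Krahn inequality gives
\[
d\nu\ge j_{d/2-1}\ge\frac d2-1+1.85\cdot44^{1/3}\ge\frac{d+11}2 .
\]
Hence $(2\nu)^d\ge(1+11/90)^{90}>e^{10}$. By \eqref{eq:stir},
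\[
W=(2\pi)^{-d}\omega_d^2(d\nu)^d\ge\frac{(e\nu)^d}{4d},\qquad\text{so}\qquad
\log W\ge0.306\,d+10-\log(4d).
\]
Since $\gamma>0.96$, Theorem \ref{thm:gap} yields
\[
\log\frac{N(\lambda_k)-D(\lambda_k)}d\ge0.96\bigl(0.306\,d+10-\log(4d)\bigr)-\log(1000\,d^5).
\]
The right side is increasing for $d\ge90$, and at $d=90$ it exceeds $30.3-29.5>0$. Thus $N(\lambda_k)\ge k+d$, that is, $\mu_{k+d}<\lambda_k$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BLL} H.~J.~Brascamp, E.~H.~Lieb, J.~M.~Luttinger, \emph{A general rearrangement inequality for multiple integrals}, J. Funct. Anal. 17 (1974), 227--237.

\bibitem{DTGA} G.~De~Palma, D.~Trevisan, V.~Giovannetti, L.~Ambrosio, \emph{Gaussian optimizers for entropic inequalities in quantum information}, arXiv:1803.02360.

\bibitem{F04} N.~Filonov, \emph{On an inequality between Dirichlet and Neumann eigenvalues for the Laplace operator}, Algebra i Analiz 16 (2004), no.~2, 172--176.

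\bibitem{F26} N.~Filonov, \emph{Inequalities between Dirichlet and Neumann eigenvalues in large dimensions}, arXiv:2606.30120.

\bibitem{F26b} N.~Filonov, \emph{On the inequality $\mu_3<\lambda_1$ for the eigenvalues of the Laplace operator}, arXiv:2610.13180.

\bibitem{FG} P.~Freitas, M.~Gama, \emph{On the (growing) gap between Dirichlet and Neumann eigenvalues}, arXiv:2405.18079.

\bibitem{Fr} L.~Friedlander, \emph{Some inequalities between Dirichlet and Neumann eigenvalues}, Arch. Rational Mech. Anal. 116 (1991), 153--160.

\bibitem{GA} Y.~Gao, G.~Adesso, \emph{Gaussian is all you need: R\'enyi optimizers and optical channel simulation}, arXiv:2611.33955.

\bibitem{King} C.~King, \emph{Maximal $p$-norms of entanglement breaking channels}, Quantum Inf. Comput. 3 (2003), 186--190.

\bibitem{Kr} P.~Kr\"oger, \emph{Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space}, J. Funct. Anal. 106 (1992), 353--357.

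\bibitem{LW} H.~A.~Levine, H.~F.~Weinberger, \emph{Inequalities between Dirichlet and Neumann eigenvalues}, Arch. Rational Mech. Anal. 94 (1986), 193--208.

\bibitem{LMP} M.~Levitin, D.~Mangoubi, I.~Polterovich, \emph{Topics in Spectral Geometry}, American Mathematical Society, 2023.

\bibitem{Lieb} E.~H.~Lieb, \emph{Gaussian kernels have only Gaussian maximizers}, Invent. Math. 102 (1990), 179--208.

\bibitem{LT} E.~H.~Lieb, W.~Thirring, \emph{Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities}, in: Studies in Mathematical Physics, Princeton University Press, 1976, 269--303.

\bibitem{Lut} J.~M.~Luttinger, \emph{Generalized isoperimetric inequalities}, J. Math. Phys. 14 (1973), 586--593.

\bibitem{Nev} J.~Neveu, \emph{Sur l'esp\'erance conditionnelle par rapport \`a un mouvement brownien}, Ann. Inst. H. Poincar\'e B 12 (1976), 105--109.

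\bibitem{QW} C.~K.~Qu, R.~Wong, \emph{``Best possible'' upper and lower bounds for the zeros of the Bessel function $J_\nu(x)$}, Trans. Amer. Math. Soc. 351 (1999), 2833--2859.

\bibitem{R25} J.~Rohleder, \emph{Inequalities between Neumann and Dirichlet Laplacian eigenvalues on planar domains}, Math. Ann. (2025).

\bibitem{R26} J.~Rohleder, \emph{A strict Neumann--Dirichlet eigenvalue inequality on planar domains}, arXiv:2611.31134.

\bibitem{SF} Yu.~Safarov, N.~Filonov, \emph{Asymptotic estimates of the difference between the Dirichlet and Neumann counting functions}, Funct. Anal. Appl. 44 (2010), 286--294.

\bibitem{TZ} Q.~Tang, H.~Zhang, \emph{Neumann--Dirichlet eigenvalue comparison at the first Dirichlet threshold in the plane}, arXiv:2609.05893.

\bibitem{Tom} P.~A.~Tomas, \emph{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. 81 (1975), 477--478.

\end{thebibliography}
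\end{document}
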